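\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\ve}{\varepsilon}
\newcommand{\rmd}{{\rm d}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\halmos}{\hfill$\square$\bigskip}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1}.\ }

\begin{document}
\title{The Exact Hausdorff Measure of the Range and Graph of an Arbitrary L\'evy Process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the range of every L\'evy process in $\R^d$, other than a compound Poisson process, has an exact Hausdorff measure function, and we give a formula for one in terms of the potential measure. The same is done for the graph. We also characterise all such functions. If the process does not return to its starting point and $T(r)$ is its sojourn time in the ball of radius $r$, then, for every gauge $h$, the Hausdorff $h$-measure of the range up to time $t$ is $\kappa t$, where $1/\kappa$ agrees with $\limsup_{r\to0}T(r)/h(r)$ up to factors depending only on $d$. No scaling, symmetry or regular variation is assumed.
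\end{abstract}

\section{Introduction}\label{s1}

The problem of measuring the path of a L\'evy process $X$ exactly begins with L\'evy's work \cite{Le} on Brownian motion. One looks for a nonrandom function $h$ whose Hausdorff measure $\Hm^h$ satisfies
\begin{equation}\label{exact}
0<\Hm^h(X[0,t])<\infty\quad\text{for all }t>0,\ \text{a.s.},
\end{equation}
where $X[0,t]=\{X_s:0\le s\le t\}$. Such an $h$ is called {\em exact}. Exact functions have been found for Brownian motion \cite{CT,Ray,T64}, for stable processes \cite{TW,T67,PT77}, for processes with stable components \cite{PT69}, for general subordinators \cite{FP}, for a class of symmetric processes \cite{Du}, and for certain operator semistable processes \cite{KW}. For an arbitrary L\'evy process the Hausdorff dimension of the range is known \cite{P,KXZ}. The exact measure problem, for which see the surveys \cite{T86,X}, has to our knowledge remained open, even as regards the existence of $h$. We solve it here.

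The classical results are tied to the behaviour of the sojourn time
\begin{equation}\label{Tdef}
T(r)=\int_0^\zeta {\bf 1}_{\{|X_s|\le r\}}\,\rmd s,\qquad r>0,
\end{equation}
where $\zeta$ is an exponential time of mean 1, independent of $X$. Put
\begin{equation}\label{Ldef}
\Lambda=\Lambda_h=\limsup_{r\to0}\frac{T(r)}{h(r)}.
\end{equation}
If $\Lambda<\infty$, the density theorem of Rogers and Taylor \cite{RT} shows that the range has positive measure. If $\Lambda>0$, one obtains an economical cover of the points $X_t$ for Lebesgue almost all $t$. The difficulty lies with the remaining points. The usual treatment of them needs a quantitative form of the statement $\Lambda>0$, and this is where special features of the process, such as scaling, come in.

We prove that $\Lambda>0$ is by itself enough, for every $h$ and every process which does not return to its starting point. A version in expectation holds for all L\'evy processes (Theorem \ref{thm1}). We then construct an exact function for every process which is not compound Poisson (Theorem \ref{thm2}).

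Our approach has features in common with the work of Griffin and Maller \cite{GM} on the stability of passage times. They assume nothing about their norming function, and deduce the regularity they need by cutting the path into independent pieces. They also identify limits as constants by using the degeneracy of bounded infinitely divisible laws. Similar steps appear here for sojourn times and Hausdorff measures. The new ingredient is that cutting the path at a typical time gives a differential inequality for the cost of covering it (Proposition \ref{key}).

Section \ref{s2} gives two-sided estimates for the distribution of $T(r)$. The results on the range are stated in Section \ref{s3} and proved in Section \ref{s4}. Section \ref{s5} deals with the graph.

The following notation is used throughout. $X$ is a L\'evy process in $\R^d$, $d\ge1$, with c\`adl\`ag paths, $X_0=0$, and $Ee^{{\rm i}\xi\cdot X_t}=e^{-t\Psi(\xi)}$. Compound Poisson processes have no drift, and include the zero process. We call $X$ {\em non-returning} if
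\[
P(X_t=0\text{ or }X_{t-}=0\text{ for some }t>0)=0,
\]
and {\em returning} otherwise. The closed ball with centre $z$ and radius $r$ is $B(z,r)$, and $B_r=B(0,r)$. The occupation and potential measures are
\[
\mu(A)=\int_0^\zeta{\bf 1}_{\{X_s\in A\}}\,\rmd s,\qquad U(A)=E\mu(A)=\int_0^\infty e^{-s}P(X_s\in A)\,\rmd s,
\]
and we write $U(r)=U(B_r)=ET(r)$, which is positive for $r>0$. The $L^q(P)$ norm is $\|\cdot\|_q$. The letters $c,C$, with or without subscripts, denote positive constants depending only on $d$.

A {\em gauge} is a nondecreasing function $h:(0,\infty)\to(0,\infty)$ such that $h(0+)=0$ and $h(r)/r^d$ is nonincreasing. We set $h(0)=0$ and
\[
\Hm^h_\delta(A)=\inf\Big\{\sum_ih(\diam A_i):A\subset\bigcup_iA_i,\ \diam A_i\le\delta\Big\},\qquad \Hm^h=\lim_{\delta\to0}\Hm^h_\delta .
\]
Nothing is lost by the condition on $h(r)/r^d$. Indeed, if $g$ is nondecreasing with $g(0+)=0$, then
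\begin{equation}\label{reg}
\widetilde g(r)=\inf_{s>0}\,g(s)\max(1,r/s)^d
\end{equation}
is either a gauge or identically zero, and subdividing covers gives $\Hm^{\widetilde g}\le\Hm^g\le C\Hm^{\widetilde g}$. The image of a bounded interval under $X$ differs from its compact closure by a countable set. It is therefore a Borel set, and its $\Hm^h$-measure is a random variable.

\section{Sojourn Times of $X$}\label{s2}

We first record the regularity which comes from restarting $X$ at a passage time. For $t,r>0$ let
\[
\pi(t,r)=P\big(|X_s|\le r\text{ for some }s\in[t,\zeta)\big),\qquad
V(t,r)=\int_t^\infty e^{-s}P(|X_s|\le r)\,\rmd s .
\]

\begin{lem}\label{restart}
For compact $A\subset\R^d$, $q\ge1$, $a\ge1$ and $t,r>0$,
\begin{gather}
\|\mu(A)\|_q\le\|\mu(A-A)\|_q,\label{AA}\\
\|T(ar)\|_q\le Ca^d\|T(r)\|_q,\label{doub}\\
\pi(t,r)U(r)\le V(t,2r)\le \pi(t,2r)U(4r).\label{hit}
\end{gather}
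\end{lem}

\pf{Lemma \ref{restart}}
Let $\tau$ be the entrance time of $A$. Given $\tau<\zeta$, the process $X_{\tau+\cdot}-X_\tau$, run for time $\zeta-\tau$, is a copy of $X$ run for time $\zeta$. It lies in $A-A$ whenever $X_{\tau+\cdot}$ lies in $A$, which gives \eqref{AA}. For \eqref{doub}, cover $B_{ar}$ by $Ca^d$ compact sets of diameter at most $r$. For \eqref{hit}, restart at the first entrance after time $t$ into $B_r$, respectively $B_{2r}$.
\halmos

The upper tail of $T(r)$ is not determined by $U(r)$, since a process with a preferred direction finds it hard to stay in a ball. The quantity which takes account of this is
\begin{equation}\label{Wdef}
W(r,m)=m\min_{|\theta|\le m/r}\int_{B_r}e^{\theta\cdot y}\,U(\rmd y),\qquad r>0,\ m\ge1 .
\end{equation}
Directly from the definition,
\begin{equation}\label{Wel}
W(r,m)\le mU(r)\qquad\text{and}\qquad W(r,am)\le aW(r,m),\quad a\ge1 .
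\end{equation}

\begin{prop}\label{tails}
For all $r>0$ and $m\ge1$,
\begin{gather}
cW(r,m)\le\|T(r)\|_{4m}\le CW(r,m),\label{mom}\\
P\big(T(r)\ge CW(r,m)\big)\le e^{-2m}.\label{up}
\end{gather}
There is an $m_0$, depending only on $d$, such that for all $r>0$ and $m\ge m_0$,
\begin{equation}\label{low}
P\big(T(r)\ge cW(r,m)\big)\ge e^{-m}.
\end{equation}
\end{prop}

\pf{Proposition \ref{tails}}
Replacing $X$ by $X/r$, we may take $r=1$. Let $M(\vartheta)=\int_{B_1}e^{\vartheta\cdot y}U(\rmd y)$, let $\theta$ minimise this over $|\vartheta|\le m$, and write $M=M(\theta)=W(1,m)/m$. The Markov property gives Kac's moment formula: for Borel $f\ge0$,
\begin{equation}\label{kac}
E\Big(\int f\,\rmd\mu\Big)^k=k!\int\prod_{j=1}^kf(s_j)\,U(\rmd y_1)\cdots U(\rmd y_k),\qquad s_j=y_1+\dots+y_j .
\end{equation}
If every $s_j$ is in $B_{1/2}$, then every $y_j$ is in $B_1$ and $\theta\cdot s_k\ge-m/2$. Hence $ET(1/2)^k\le k!\,e^{m/2}M^k$, and by \eqref{doub},
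\begin{equation}\label{momup}
\|T(1)\|_k\le CkM\quad\text{for all integers }k\ge m .
\end{equation}
This proves the upper bound in \eqref{mom}, and \eqref{up} follows by Markov's inequality.

For the lower bounds, let $b$ and $\Sigma$ be the mean and covariance matrix of the probability measure
\[
\lambda(\rmd y)=M^{-1}e^{\theta\cdot y}{\bf 1}_{B_1}(y)\,U(\rmd y).
\]
We first show that
\begin{equation}\label{mean}
|b|\le C/m .
\end{equation}
Each slab $B_1\cap\{-j-1\le\theta\cdot y\le-j\}$ is a union of $C$ compact sets $A$ of diameter at most 1. For these, $A-A\subset B_1\cap\{|\theta\cdot y|\le1\}$, so $U(A)\le eM$ by \eqref{AA}. Therefore
\[
M(\theta/2)\le M+CM\sum_{j\ge0}e^{-j/2}\le CM .
\]
Now $b$ is the gradient of the convex function $\log M(\cdot)$ at $\theta$. If $|\theta|<m$ then $b=0$. Otherwise $b=-|b|\theta/m$, and convexity gives $\log M(\theta/2)\ge\log M+m|b|/2$. Thus \eqref{mean} holds.

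Next we steer a random walk towards the origin. Put $u(s)=s/|s|$, with $u(0)=0$. Define random vectors $y_1,y_2,\dots$, with $S_j=y_1+\dots+y_j-jb$ and $S_0=0$, by letting the conditional law of $y_{j+1}$ given $y_1,\dots,y_j$ be
\[
\Big(1-\tfrac14(y-b)\cdot u(S_j)\Big)\lambda(\rmd y).
\]
The factor in brackets lies in $[1/2,3/2]$ and has $\lambda$-integral 1. The conditional mean of $S_{j+1}-S_j$ is $-\frac14\Sigma u(S_j)$, and $S_j$ lies in the range of $\Sigma$. So, with $\Sigma^+$ the pseudo-inverse of $\Sigma$,
\[
E\big(S_{j+1}\cdot\Sigma^+S_{j+1}\big)-E\big(S_j\cdot\Sigma^+S_j\big)\le-\tfrac12E|S_j|+\tfrac32d .
\]
Let $n=\lceil m\rceil$. Summing gives $\sum_{j<2n}E|S_j|\le6dn$, so there is a $k\in[n,2n)$ with $E|S_k|\le6d$. By \eqref{mean}, the sums $s_j=S_j+jb$ then satisfy
\begin{equation}\label{steer}
\sum_{j\le k}E|s_j|+mE|s_k|\le Ck .
\end{equation}

The law of $(y_1,\dots,y_k)$ has density at most $(3/(2M))^ke^{\theta\cdot s_k}$ with respect to $U^{\otimes k}$. Take $f(y)=e^{-|y|}$ in \eqref{kac}. By Jensen's inequality and \eqref{steer},
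\[
E\Big(\int f\,\rmd\mu\Big)^k\ge k!\Big(\frac{2M}3\Big)^kE\exp\Big(-\sum_{j\le k}|s_j|-m|s_k|\Big)\ge(ckM)^k .
\]
On the other hand, tiling $\R^d$ by cubes of diameter 1 and using \eqref{AA} shows that $\|\int f\,\rmd\mu\|_k\le C\|T(1)\|_k$. Hence $\|T(1)\|_k\ge ckM$. As $m\le k\le4m$, this completes the proof of \eqref{mom}.

Finally, apply the Paley--Zygmund inequality to $T(1)^k$, using \eqref{momup} for the moment of order $2k$. This gives
\[
P\big(T(1)\ge c_1W(1,m)\big)\ge\frac14\Big(\frac{\|T(1)\|_k}{\|T(1)\|_{2k}}\Big)^{2k}\ge e^{-C_1m},\qquad m\ge1,
\]
with $C_1\ge1$. For $m\ge m_0:=C_1$, replace $m$ by $m/C_1$ and use \eqref{Wel} to get \eqref{low}.
\halmos

\noindent{\bf Remark:}\ If $X$ is symmetric, the integral in \eqref{Wdef} is even and convex in $\theta$, so $W(r,m)=mU(r)$. For a stable subordinator of index $\alpha$, $W(r,m)$ is of order $r^\alpha m^{1-\alpha}$ for $r\le1$.

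\section{Hausdorff Measure of the Range}\label{s3}

The first theorem shows that the sojourn time determines the measure of the range, whatever the gauge. We use the conventions $1/0=\infty$ and $1/\infty=0$, and write $|A|$ for the Lebesgue measure of a set $A$ of times.

\begin{thm}\label{thm1}
Let $X$ be any L\'evy process in $\R^d$ and $h$ any gauge.

\noindent(a)\ If $\Lambda'$ is an independent copy of the random variable $\Lambda$ in \eqref{Ldef}, then
\begin{equation}\label{main}
c\,E\frac1{\Lambda+\Lambda'}\le E\,\Hm^h(X[0,\zeta])\le C\,E\frac1{\Lambda+\Lambda'} .
\end{equation}

\noindent(b)\ Suppose $X$ is non-returning. Then $\Lambda$ is a.s.\ a constant in $[0,\infty]$. If $\Lambda=0$, then a.s.\ $\Hm^h(X[0,t])=\infty$ for all $t>0$. If $\Lambda>0$, there is a constant $\kappa\in[c/\Lambda,C/\Lambda]$ such that, a.s.,
\begin{equation}\label{linear}
\Hm^h(X(A))=\kappa|A|\quad\text{for all bounded Borel sets }A\subset[0,\infty).
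\end{equation}
In particular, $h$ is exact if and only if $0<\Lambda<\infty$.
\end{thm}

To produce an exact function we need a sequence of radii containing many at which the sojourn times are nearly independent. Call a sequence $r_k\downarrow0$, $k\ge3$, {\em admissible} if there are an integer $p\ge1$ and times $t_j>0$, with $t_{j+1}\le t_j/2$ for large $j$, such that the radii $\rho_j=r_{j^p}$ satisfy
\begin{equation}\label{adm}
\sum_{j\ge3}\left(P\big(|X_{2t_{j+1}}|>\rho_j\big)+\frac{V(t_j,2\rho_j)}{U(\rho_j)}\right)<\infty .
\end{equation}
This condition involves only the laws of the individual variables $X_t$.

\begin{thm}\label{thm2}
Every L\'evy process in $\R^d$ which is not compound Poisson has an exact gauge. More precisely:

\noindent(a)\ If $X$ is non-returning, admissible sequences exist. For any one of them,
\begin{equation}\label{hdef}
h(r)=\inf_{k\ge3}\ W(r_k,\log k)\max(1,r/r_k)^d
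\end{equation}
is an exact gauge, and \eqref{linear} holds with $c\le\kappa\le Cp$.

\noindent(b)\ If $X$ is returning and not compound Poisson, there is an exact gauge $h$ with $cU(r)\le h(r)\le U(r)$.
\end{thm}

The exception is unavoidable, since $X[0,t]$ is finite when $X$ is compound Poisson. Under mild growth conditions on $\Psi$, the function \eqref{hdef} takes a familiar form.

\begin{cor}\label{cor1}
Suppose there are $\alpha>0$, $\beta>0$ and a subspace $L\subset\R^d$ with $\dim L>\alpha$ such that, for large $|\xi|$,
\[
|\Psi(\xi)|\le|\xi|^\alpha(\log|\xi|)^\beta\ \ (\xi\in\R^d),\qquad {\rm Re}\,\Psi(\xi)\ge|\xi|^\alpha(\log|\xi|)^{-\beta}\ \ (\xi\in L).
\]
Then $X$ is non-returning, $r_k=e^{-k}$ is admissible, and the exact gauge \eqref{hdef} is of the same order as $W(r,\log\log(1/r))$ as $r\to0$.
\end{cor}

For Brownian motion with $d\ge3$ this gives the function $r^2\log\log(1/r)$ of \cite{CT}. For a stable subordinator it gives $r^\alpha(\log\log(1/r))^{1-\alpha}$, as in \cite{TW}.

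Planar Brownian motion illustrates the need for other sequences. There $U(r)$ is of order $r^2\log(1/r)$, and $V(t,2r)\le Cr^2\log(1/t)$ for small $t$. So $r_k=\exp(-e^k)$ is admissible, with $p=2$ and $t_{j+1}=\rho_j^3$. The gauge \eqref{hdef} is then of order $r^2\log(1/r)\log\log\log(1/r)$, the function of Ray and Taylor \cite{Ray,T64}.

\bigskip\noindent{\bf Remarks:}\ (i)\ In \eqref{hdef} one may take $r_k$ to decrease as fast as one likes. Exact gauges need not be unique up to constants, which is one reason for wanting the criterion in Theorem \ref{thm1}.

\noindent(ii)\ For $d=1$, part (b) of Theorem \ref{thm2} belongs to the classical theory of processes which hit points. We include a short direct proof so as to cover all cases.

\noindent(iii)\ The constant $\kappa$ is determined here only up to the stated bounds.

\section{Proofs}\label{s4}

We begin by describing the path as seen from a typical time. For $0\le t<\zeta$, let $\mu_t^-$ and $\mu_t^+$ be the occupation measures of $s\mapsto X_s-X_t$ over $[0,t]$ and $[t,\zeta]$. Let $\check\mu$ be the reflection in the origin of an independent copy of $\mu$. Then, for measurable $G\ge0$,
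\begin{equation}\label{split}
E\int_0^\zeta G(\mu_t^-,\mu_t^+)\,\rmd t=E\,G(\check\mu,\mu).
\end{equation}
To see this, note that given $\zeta>t$, the measure $\mu_t^+$ is a copy of $\mu$ independent of $\mu_t^-$. By time reversal, $\mu_t^-$ has the law of the occupation measure of $-X$ over $[0,t]$. Integrating against $e^{-t}\rmd t$ gives \eqref{split}.

By a {\em cost} we mean a function $K$ from the finite subsets of $\R^d$ to $[0,\infty)$ which is increasing, translation invariant and Borel as a function of the points, with $K(\emptyset)=0<K(\{0\})$, and which is submodular:
\begin{equation}\label{subm}
K(A\cup A')+K(A\cap A')\le K(A)+K(A').
\end{equation}
For a finite measure $w$ with finite support, put
\begin{equation}\label{Phi}
\Phi(w)=\min_{A\text{ finite}}\big\{K(A)+w(A^c)\big\}.
\end{equation}
Intersecting $A$ with any set containing $\supp w$ does not increase the expression in braces, so the minimum is attained. One may think of $\Phi(xw)$ as the price of a partial cover, when mass left uncovered is charged at rate $x$. The next result bounds the price of a complete cover by that of a partial one.

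\begin{prop}\label{key}
Let $K$ be a cost, and let $Y$ be a compound Poisson process, independent of $\zeta$, with occupation measure $\nu$ over $[0,\zeta)$. Then $F(x)=E\Phi(x\nu)$ satisfies
\begin{equation}\label{ode}
F'(x)\le\big(F(x)/x\big)^2\quad\text{for a.e. }x>0 .
\end{equation}
Consequently, if $F(x)\le x/2$ for some $x>0$, then $EK(Y[0,\zeta))\le x$.
\end{prop}

The inequality \eqref{ode} is akin to the fact, familiar from \cite{ET}, that the proportion of times at which a transient random walk is at a site it visits only once is the square of its escape probability. The proof uses standard properties of submodular minimisation \cite{Ed,To}, which we verify in the next lemma. Say that $z\in\R^d$ is {\em full} for $w$ if it belongs to some minimiser in \eqref{Phi}.

\begin{lem}\label{full}
Let $w$ and $v$ be finite measures with finite support. Every point which is full for $w$ is full for $w+v$. The right derivative of $s\mapsto\Phi(w+sv)$ at $0$ is $v\{z:z\text{ is not full for }w\}$.
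\end{lem}

\pf{Lemma \ref{full}}
Let $A$ and $A'$ be minimisers for $w$ and $w+v$. By \eqref{subm} and the minimality of $A$,
\[
K(A\cup A')-K(A')\le K(A)-K(A\cap A')\le w(A\setminus A')\le(w+v)(A\setminus A').
\]
So $A\cup A'$ is a minimiser for $w+v$, which proves the first claim. Taking $v=0$ shows that the union of two minimisers for $w$ is again a minimiser.

Now $\Phi(w+sv)$ is the minimum of finitely many affine functions of $s$, indexed by the sets $A\subset\supp(w+v)$. Its right derivative at 0 is the least value of $v(A^c)$ among those $A$ which are minimisers for $w$. This least value is attained by their union, which is the set of all full points in $\supp(w+v)$.
\halmos

\pf{Proposition \ref{key}}
Let $\chi(w)$ be 1 if the origin is not full for $w$, and 0 otherwise. By Lemma \ref{full},
\begin{equation}\label{prod}
\chi(w+v)\le\chi(w)\chi(v).
\end{equation}
Define $\nu_t^\pm$ from $Y$ as $\mu_t^\pm$ were defined from $X$. We can build up $x\nu$ by adding mass along the path, either forwards or backwards in time. Since $Y$ is piecewise constant and $K$ is translation invariant, Lemma \ref{full} gives
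\[
\Phi(x\nu)=x\int_0^\zeta\chi(x\nu_t^-)\,\rmd t=x\int_0^\zeta\chi(x\nu_t^+)\,\rmd t .
\]
Hence, by \eqref{split} for $Y$,
\begin{equation}\label{onesided}
E\chi(x\check\nu)=E\chi(x\nu)=F(x)/x .
\end{equation}
We can also increase all the masses in proportion. By Lemma \ref{full} and \eqref{prod}, the right derivative of $x\mapsto\Phi(x\nu)$ is
\[
\int_0^\zeta\chi(x\nu_t^-+x\nu_t^+)\,\rmd t\le\int_0^\zeta\chi(x\nu_t^-)\chi(x\nu_t^+)\,\rmd t .
\]
By \eqref{split} and \eqref{onesided}, the right side has mean $(F(x)/x)^2$. Since $x\mapsto\Phi(x\nu)$ is Lipschitz with constant $\zeta$, we conclude that $F$ is Lipschitz and satisfies \eqref{ode}.

As $F>0$ on $(0,\infty)$, \eqref{ode} says that $1/F(x)-1/x$ is nondecreasing. If $F(x)\le x/2$, then $1/F(y)\ge1/x$ for all $y\ge x$. Finally, $\Phi(y\nu)\uparrow K(\supp\nu)=K(Y[0,\zeta))$ as $y\to\infty$.
\halmos

Dyadic Hausdorff content is known to be submodular (see, e.g., \cite{YY}), but it is not translation invariant. We remedy this by averaging over the position of the grid. Fix a gauge $h$ and integers $0\le l\le n$. For $\omega\in\R^d$, consider the half-open dyadic cubes of sides $2^{-j}$, $l\le j\le n$, translated by $\omega$. For finite $A$, let $K^\omega(A)$ be the least value of $\sum_Qh({\rm side}\,Q)$ over covers of $A$ by such cubes, and set
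\[
K_{l,n}(A)=\int_{[0,1)^d}K^\omega(A)\,\rmd\omega .
\]

\begin{lem}\label{cost}
$K_{l,n}$ is a cost. For finite $A$:

\noindent(i)\ if $A$ lies in a ball of radius $2r$, where $2^{-n}\le r\le2^{-l}$, then $K_{l,n}(A)\le Ch(r)$;

\noindent(ii)\ if $A'$ lies in the open $2^{-n}$-neighbourhood of $A$, then $\Hm^h_{\delta_l}(A')\le CK_{l,n}(A)$, where $\delta_l=3\sqrt d\,2^{-l}$.
\end{lem}

\pf{Lemma \ref{cost}}
We have $K^\omega(A+z)=K^{\omega-z}(A)$, and this is $\mathbb Z^d$-periodic in $\omega$, so $K_{l,n}$ is translation invariant. For \eqref{subm}, fix $\omega$ and list together the cubes of optimal covers of $A$ and $A'$. Select one copy of each maximal cube in the list. The selected cubes are disjoint and cover $A\cup A'$. A point of $A\cap A'$ lies in two entries of the list, so the unselected entries cover $A\cap A'$. Thus $K^\omega$ satisfies \eqref{subm}, and so does its average. The other properties of a cost are clear.

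For (i), choose $j$ with $2^{-j}\le r<2^{1-j}$. The ball meets at most $9^d$ cubes of side $2^{-j}$. For (ii), replace each cube in an optimal cover of $A$ by the concentric cube of three times the side, and use $h(3\sqrt d\,s)\le(3\sqrt d)^dh(s)$.
\halmos

\pf{Theorem \ref{thm1}}
(a)\ Let
\[
D(z)=\limsup_{r\to0}\frac{\mu(B(z,r))}{h(r)},\qquad J=\int\frac{\mu(\rmd z)}{D(z)}=\int_0^\zeta\frac{\rmd t}{D(X_t)} .
\]
By \eqref{split}, $EJ=E\big[1/\limsup_{r\to0}\{(T(r)+T'(r))/h(r)\}\big]$, where $T'$ is an independent copy of $T$. Hence
\begin{equation}\label{EJ}
E\frac1{\Lambda+\Lambda'}\le EJ\le2E\frac1{\Lambda+\Lambda'} .
\end{equation}
Put $A_j=\{z\in X[0,\zeta]:2^j<D(z)\le2^{j+1}\}$ for $j\in\mathbb Z$.

The lower bound is the argument of \cite{RT}. Suppose $D<a$ on a Borel set $A$, and let $A^\delta$ consist of those $z\in A$ with $\mu(B(z,r))\le ah(r)$ for all $r\le\delta$. Any set of diameter $r\le\delta$ which meets $A^\delta$ has mass at most $ah(r)$. Letting $\delta\to0$ gives $\Hm^h(A)\ge\mu(A)/a$. Applying this to each $A_j$, and to $X[0,\zeta]\cap\{D=0\}$, yields
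\begin{equation}\label{RT}
\Hm^h(X[0,\zeta])\ge J/2 .
\end{equation}

For the upper bound we may assume $EJ<\infty$, so that $\mu\{D=0\}=0$ a.s. Let $\eta$ be a rate one Poisson process independent of $(X,\zeta)$, and set
\[
Y^N_t=X_{\eta(Nt)/N},\qquad N=1,2,\dots
\]
Each $Y^N$ is compound Poisson. Let $\nu_N$ and $R_N$ be its occupation measure and range over $[0,\zeta)$. Since $\eta(Nt)/N\to t$ and $X$ has only countably many jumps, $\nu_N\to\mu$ weakly a.s. Also, for each $t<\zeta$, the point $X_{\lceil Nt\rceil/N}$ belongs to $R_N$ for large $N$ and tends to $X_t$. As $X[0,\zeta)$ is bounded, it lies in any given neighbourhood of $R_N$ of fixed radius once $N$ is large. So by Lemma \ref{cost}(ii) and Fatou's lemma,
\begin{equation}\label{fatou}
E\,\Hm^h_{\delta_l}(X[0,\zeta))\le C\liminf_{N\to\infty}EK_{l,n}(R_N),\qquad n\ge l .
\end{equation}

Fix $l$ and $x>0$, and let $\Phi_n$ be the function \eqref{Phi} for the cost $K_{l,n}$. We claim that
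\begin{equation}\label{partial}
\limsup_{n\to\infty}\limsup_{N\to\infty}\Phi_n(x\nu_N)\le C_2J\quad\text{a.s.}
\end{equation}
We use Vitali's theorem for Radon measures \cite[Theorem 2.8]{Ma}: if each point of a set is the centre of arbitrarily small balls from a family of closed balls, then a countable disjoint subfamily covers $\mu$-almost all of the set.

Fix the path and $\ve>0$. Choose open sets $G_j\supset A_j$ with $\sum_j2^{-j}\mu(G_j\setminus A_j)<\ve$. Apply the theorem to $A_j$ and the balls $B(z,r)\subset G_j$ with $r\le2^{-l}$ and $\mu(B(z,r))>2^jh(r)$. The radii of the resulting balls satisfy $\sum h(r)\le2^{-j}\mu(G_j)$. In the same way, almost all of $\{D=\infty\}$ can be covered by balls of radii at most $2^{-l}$ with $\sum h(r)<\ve$. From all these balls retain finitely many, leaving uncovered a set of mass less than $\ve/x$. Their radii satisfy $\sum h(r)\le2J+2\ve$.

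Let $G$ be the union of the open balls with the same centres and twice the radii. Once $2^{-n}$ is smaller than all the radii, Lemma \ref{cost}(i) and subadditivity give
\[
\Phi_n(x\nu_N)\le K_{l,n}(R_N\cap G)+x\nu_N(G^c)\le C_2(J+\ve)+x\nu_N(G^c).
\]
Since $G^c$ is closed, $\limsup_Nx\nu_N(G^c)\le x\mu(G^c)<\ve$. This proves \eqref{partial}.

Now take any $x>2C_2EJ$. Because $\Phi_n(x\nu_N)\le x\zeta$, \eqref{partial} and the reverse Fatou lemma provide an $n$ such that $E\Phi_n(x\nu_N)\le x/2$ for all large $N$. For these $N$, Proposition \ref{key} gives $EK_{l,n}(R_N)\le x$. Insert this in \eqref{fatou}, and let $l\to\infty$ and then $x\downarrow2C_2EJ$. We obtain $E\Hm^h(X[0,\zeta])\le C\,EJ$. Together with \eqref{EJ} and \eqref{RT}, this proves \eqref{main}.

\medskip\noindent(b)\ A non-returning process is bounded away from 0 on each compact subset of $(0,\infty)$. So $\Lambda$ is unchanged if $\zeta$ is replaced in \eqref{Tdef} by any fixed $t>0$, and it is constant by Blumenthal's zero-one law. If $\Lambda=0$, then $D=0$ $\mu$-a.e.\ by \eqref{split}. Then \eqref{RT} gives $\Hm^h(X[0,\zeta])=\infty$ a.s., and the claim follows since $\zeta$ is independent of $X$.

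Let $\Lambda>0$. For the process $s\mapsto X_{ts}$, the constant in \eqref{Ldef} is $\Lambda/t$. Applying (a) to this process, and using $P(\zeta>1)=e^{-1}$, we get
\begin{equation}\label{rate}
E\,\Hm^h(X[0,t])\le Ct/\Lambda,\qquad t>0 .
\end{equation}
For a bounded interval $I=[s,t)$, let $\mathcal N(z,I)$ be the number of times in $I$ at which $X$ equals $z$. If $I_{n,i}$, $1\le i\le2^n$, are the equal half-open parts of $I$, then $\sum_i{\bf 1}_{X(I_{n,i})}(z)\uparrow\mathcal N(z,I)$. Hence
\[
Z(I):=\int\mathcal N(z,I)\,\Hm^h(\rmd z)=\lim_{n\to\infty}\sum_i\Hm^h(X(I_{n,i})),
\]
and $EZ(I)\le C|I|/\Lambda$ by \eqref{rate}. The process $Z_t=Z([0,t))$ is thus finite and nondecreasing. It has stationary independent increments, because $\Hm^h$ is translation invariant.

The process $Z$ is also continuous. Indeed, as $I$ shrinks to $t$, we have $\mathcal N(z,I)\to0$ for each $z\ne X_t$ with $\mathcal N(z,[0,t+1))<\infty$, and dominated convergence applies. So the infinitely divisible law of $Z_t$ is both normal and bounded below, and must be degenerate. Thus $Z_t=\kappa t$ for a constant $\kappa$. Covering $A$ by intervals, we deduce that a.s.
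\begin{equation}\label{ac}
\Hm^h(X(A))\le\kappa|A|\quad\text{for all bounded Lebesgue measurable }A .
\end{equation}

Since $X$ is non-returning, the Markov property and time reversal show that, for fixed $t$, a.s.\ $X_s\ne X_t$ for all $s\ne t$. By Fubini's theorem, the times at which $X$ is at a multiple point form a Lebesgue null set. By \eqref{ac}, the multiple points are then $\Hm^h$-null. Consequently $\Hm^h(X(I))=Z(I)=\kappa|I|$. For Borel $A\subset I$, applying \eqref{ac} to both $A$ and $I\setminus A$ now gives \eqref{linear}. Finally $\kappa=E\Hm^h(X[0,\zeta])$, so the bounds on $\kappa$ follow from (a).
\halmos

\pf{Theorem \ref{thm2}}
(a)\ As $X$ is non-returning, $\pi(t,r)\to0$ as $r\to0$ for each $t>0$. So $V(t,2r)/U(r)\to0$, by \eqref{hit} and \eqref{doub}. Starting from $t_3=1$, we can therefore choose $\rho_3,t_4,\rho_4,t_5,\dots$ in turn, each as small as we please, so that both parts of the $j$th term in \eqref{adm} are at most $j^{-2}$. This gives admissible sequences with $p=1$.

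Now let $(r_k)$ be any admissible sequence. Write $h_k=W(r_k,\log k)$ and define $h$ by \eqref{hdef}. Then $h$ is nondecreasing and $h(r)/r^d$ is nonincreasing. By \eqref{mom}, $h_k\ge cU(r_k)$, so $h(r)\ge cU(r)>0$ by \eqref{doub}. By \eqref{Wel},
\begin{equation}\label{hrho}
h(2\rho_j)\le2^dW(\rho_j,p\log j)\le2^dp\,W(\rho_j,\log j).
\end{equation}

With $c$ as in \eqref{low}, consider the events
\[
\Gamma_j=\Big\{\int_0^{t_j}{\bf 1}\big\{|X_{2t_{j+1}+s}-X_{2t_{j+1}}|\le\rho_j\big\}\,\rmd s\ge cW(\rho_j,\log j)\Big\}.
\]
For large $j$, the event $\Gamma_j$ depends only on the increments of $X$ over $[2t_{j+1},2t_j]$, so these events are independent. By \eqref{low} and \eqref{hit},
\[
P(\Gamma_j)\ge\frac1j-\pi(t_j,\rho_j)\ge\frac1j-\frac{V(t_j,2\rho_j)}{U(\rho_j)} .
\]
By \eqref{adm} and the Borel--Cantelli lemmas, a.s.\ infinitely many $\Gamma_j$ occur, while $|X_{2t_{j+1}}|\le\rho_j$ and $2t_j<\zeta$ for all large $j$. In view of \eqref{hrho},
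\[
T(2\rho_j)\ge(c/p)\,h(2\rho_j)\quad\text{infinitely often, a.s.}
\]
Since $T(0+)=0$, this shows that $h(0+)=0$, so $h$ is a gauge. It also shows that $\Lambda\ge c/p$. By Theorem \ref{thm1}(b), \eqref{linear} holds with $\kappa\le Cp$.

It remains to bound $\kappa$ below. By \eqref{up}, a.s.\ $T(r_k)\le C_3h_k$ for all large $k$. So, by \eqref{split}, the sets
\[
G_n=\{z:\mu(B(z,r_k))\le2C_3h_k\text{ for all }k\ge n\}
\]
satisfy $\mu(G_n)\uparrow\zeta$ a.s. A Borel set $A$ of diameter $r$ is covered by $C\max(1,r/r_k)^d$ sets of diameter at most $r_k$. Thus
\[
\mu(A\cap G_n)\le C\inf_{k\ge n}h_k\max(1,r/r_k)^d .
\]
Because $h(0+)=0$, this infimum equals $h(r)$ for all small $r$. Hence $\Hm^h(X[0,\zeta])\ge c\mu(G_n)$ for each $n$, and $\kappa\ge c$.

\medskip\noindent(b)\ Since $X$ is not compound Poisson, $U(\{0\})=0$. Indeed, if $X$ has a Gaussian part or an infinite L\'evy measure, then $X_t$ has no atoms for $t>0$ \cite[Theorem 27.4]{Sa}. Otherwise $X$ is compound Poisson plus a nonzero drift, and $P(X_t=0)>0$ for at most countably many $t$. So, by \eqref{doub}, applying \eqref{reg} to $g(r)=U(r)$ gives a gauge $h$ with $cU\le h\le U$.

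For finiteness we use a covering argument as in \cite{PT69}. Let $\tau_0=0$, and let $\tau_{i+1}$ be the first time at which $X$ is at distance at least $3r$ from all of $X_{\tau_0},\dots,X_{\tau_i}$. The balls $B(X_{\tau_i},r)$ are disjoint, so the strong Markov property gives
\[
U(r)\sum_iP(\tau_i<\zeta)\le E\zeta=1 .
\]
The balls $B(X_{\tau_i},3r)$ with $\tau_i<\zeta$ cover $X[0,\zeta)$. Hence $E\Hm^h(X[0,\zeta])\le\liminf_{r\to0}h(6r)/U(r)\le C$, which gives the upper bound in \eqref{exact}.

For positivity, let $R$ be the set of all values and left limits of $X$, and let $\check U(A)=U(-A)$. Since $X$ is returning, there is a $t>0$ such that a return occurs after time $t$ with positive probability. By the Markov property, $P(-X'_s\in R)>0$ for all $s\le t$, where $X'$ is an independent copy of $X$. Integrating over $s$ gives $E\check U(R)>0$. By \eqref{AA}, $\check U(A)\le Ch(\diam A)$ for compact $A$, so $\Hm^h(R)\ge c\check U(R)$.

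It follows that the stopping time $\tau=\inf\{t:\Hm^h(X[0,t])>0\}$ is finite with positive probability. On that event $\Hm^h(X[0,\tau])=0$, so $\Hm^h(X[\tau,\tau+t])>0$ for all $t>0$. The strong Markov property at $\tau$ now gives the lower bound in \eqref{exact}.
\halmos

\pf{Corollary \ref{cor1}}
In this proof the implied constants may depend on $X$. Let $n=\dim L$ and $\ell=(\log(1/r))^\beta$, with $r$ small. The truncation inequality for characteristic functions gives
\[
P(|X_t|>r)\le Ct\sup_{|\xi|\le C/r}|\Psi(\xi)|=O(tr^{-\alpha}\ell),
\]
and hence $1/U(r)=O(r^{-\alpha}\ell)$. Esseen's concentration inequality, applied to the projection of $X_s$ on $L$, gives
\[
e^{-s}P(|X_s|\le2r)\le Cr^n\int_{L\cap B_{1/r}}e^{-s(1+{\rm Re}\,\Psi(\xi))}\,\rmd\xi=O\big(r^n(\ell/s)^{n/\alpha}\big).
\]
Thus $V(t,2r)=O(r^n\ell^{n/\alpha}t^{1-n/\alpha})$. Taking $t=r^\alpha$ shows also that $U(r)=O(r^{\alpha/2})$.

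Let $p=2$, so that $\rho_j=e^{-j^2}$, and put $t_j=\rho_j^\alpha e^{\alpha j}$. Then $t_{j+1}=\rho_j^\alpha e^{-\alpha j}$, and the $j$th term of \eqref{adm} is at most a power of $j$ times $e^{-\alpha j}+e^{-(n-\alpha)j}$. So $(e^{-k})$ is admissible. By \eqref{hit}, $\pi(t_j,\rho_j)\to0$, so $X$ is non-returning.

By \eqref{doub}, \eqref{Wel} and \eqref{mom}, $W(r,\log\log(1/r))$ is of order $h_k$ for $r\in[r_{k+1},r_k]$. Since $h(r_k)\le h_k$, it suffices to show that $h_k=O(h_i\max(1,r_k/r_i)^d)$ as $k\to\infty$, uniformly in $i$. For $i\ge k$ this follows from \eqref{doub} and \eqref{mom}. For $\sqrt k\le i<k$, we have $h_k\le2W(r_k,\frac12\log k)\le Ch_i$ by \eqref{Wel} and \eqref{mom}. For $i<\sqrt k$, we have $h_i\ge cU(r_i)\ge cU(1)e^{-d\sqrt k}$, whereas $h_k=O(e^{-\alpha k/2}\log k)$.
\halmos

\section{Hausdorff Measure of the Graph}\label{s5}

Exact functions for the graph ${\rm Gr}(A)=\{(t,X_t):t\in A\}$ of a stable process were found in \cite{JP,PT69,PT77}. For any $X$, the space-time process $(t,X_t)$ is a non-returning L\'evy process in $\R^{d+1}$. The results of Section \ref{s3} therefore apply to it with no exceptional case. In this section gauges are understood to be gauges for $\R^{d+1}$.

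\begin{thm}\label{thm3}
Let $X$ be any L\'evy process in $\R^d$.

\noindent(a)\ There is a gauge $h$ such that, a.s., $\Hm^h({\rm Gr}(A))=|A|$ for all Borel sets $A\subset[0,\infty)$.

\noindent(b)\ For any gauge $h$, $\Hm^h({\rm Gr}[0,1])$ is a.s.\ zero, positive and finite, or infinite, according as the a.s.\ constant
\[
\limsup_{r\to0}\frac1{h(r)}\int_0^r{\bf 1}_{\{|X_s|\le r\}}\,\rmd s
\]
is infinite, positive and finite, or zero.
\end{thm}

\pf{Theorem \ref{thm3}}
For (a), take the gauge \eqref{hdef} of the space-time process and divide it by $\kappa$. For (b), the limit superior is constant by Blumenthal's zero-one law. For small $r$, the integral lies between the sojourn times of the space-time process in the balls of radii $r$ and $2r$. Since $h(2r)\le2^{d+1}h(r)$, the result follows from Theorem \ref{thm1}(b).
\halmos

\end{document}
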